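\documentclass[10pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[a4paper, centering]{geometry}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\frakb}{\mathfrak{b}}
\newcommand{\frakc}{\mathfrak{c}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
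\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sHom}{\mathcal{H}\mathrm{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title{Effective base point freeness for $F$-pure varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a characteristic $p$ analog of Koll\'ar's effective base point free theorem, for ample divisors on sharply $F$-pure pairs of any dimension. The bound is independent of $p$, it holds over imperfect fields, and in families it involves only the dimension of the fibers. As a corollary, on a Frobenius split projective variety with arbitrary singularities, every ample line bundle has a very ample power whose exponent depends only on the dimension. The same is true for the anticanonical bundle of a regular Fano variety over any field of characteristic $p$.
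\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be an ample Cartier divisor on a projective variety $X$ of dimension $n$. Most boundedness arguments begin by asking which multiples of $L$ are base point free. In characteristic $0$ there is a good answer, even in the presence of singularities. Koll\'ar \cite{Kol93} proved that if $(X,\Delta)$ is klt and $aL-(K_X+\Delta)$ is nef and big, then $|mL|$ is free for an explicit $m$ depending only on $n$ and $a$, and Fujino \cite{Fuj09} obtained a log canonical version. For smooth $X$, a long line of work including \cite{Dem93, AS95, Han26} has recently led to a proof of Fujita's freeness conjecture in the preprint \cite{OAI26}.

The classical arguments rest on Kawamata--Viehweg vanishing, which fails in characteristic $p>0$. Some of the statements fail as well: for every $m$, Gu--Zhang--Zhang \cite{GZZ22} construct a smooth polarized surface on which $|K_X+mL|$ has a base point. The Frobenius morphism $F$ can stand in for the vanishing theorem when $L$ is already globally generated, see \cite{Smi97, Kee08, Sch14}, or when its Seshadri constants are known to be large, see \cite{MS14}. For an arbitrary ample divisor there are effective results on surfaces, e.g.~\cite{SB91, DCF15, Wit17}, but the problem has been open in dimension at least $3$. We refer to \cite{Ros26} for a recent account and for partial results on smooth threefolds.

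In this paper we solve it in all dimensions for $F$-pure singularities, the Frobenius-theoretic counterpart of log canonical singularities. We state the results in the next three subsections and describe the proof in the fourth. Throughout, $n\geq 1$ and
\begin{equation}
c_n:=(4n)^{4n+5}.
\end{equation}

\subsection{$F$-pure pairs}
Our pairs need not be normal, and the Cartier index of $K_X+\Delta$ may be divisible by $p$, see \S\ref{sec:pairs}.

\begin{theorem}\label{thm:pairs}
Let $(X,\Delta)$ be a projective pair of dimension $n$ over an $F$-finite field of characteristic $p$. Let $L$ be an ample Cartier divisor and let $a\geq 0$ be an integer such that $aL-(K_X+\Delta)$ is ample.
\begin{enumerate}
\item If $m\geq c_n(a+1)$, then $|mL|$ is free at every point where $(X,\Delta)$ is sharply $F$-pure.
\item If $(X,\Delta)$ is sharply $F$-pure and $m\geq (n+2)c_n(a+1)$, then $mL$ is very ample.
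\end{enumerate}
\end{theorem}

The bounds involve neither the characteristic, nor the degree of $L$, nor any numerical invariant of the singularities. They have to grow linearly with $a$, as a general line bundle of degree $1$ on a curve of large genus shows. We have not tried to optimize $c_n$. Note that the theorems of Koll\'ar and Fujino also allow $L$ to be merely nef. We do not treat that case, nor that of log canonical pairs which are not $F$-pure.

Theorem \ref{thm:pairs} controls the nef threshold of $K_X+\Delta$ without any appeal to the cone theorem, and this leads to a statement for adjoint divisors.

\begin{corollary}\label{cor:adjoint}
Let $(X,\Delta)$ be a sharply $F$-pure projective pair of dimension $n$ over an $F$-finite field, let $r\geq 1$ be an integer such that $r(K_X+\Delta)$ is Cartier, and let $A$ be an ample Cartier divisor. Then $L:=r(K_X+\Delta+(2nc_n+3)A)$ is ample, $|2c_nL|$ is free, and $2(n+2)c_nL$ is very ample.
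\end{corollary}

The closest earlier result is due to Witaszek \cite{Wit17}, who proved a statement of this shape, with far smaller constants, for klt surfaces in characteristic $p>5$. For smooth $X$ and $\Delta=0$, the corollary specializes to the weak form of Fujita's conjecture proposed by Murayama \cite[Conjecture 1.2.1(I)]{Mur24}.

\subsection{Frobenius split varieties}
Recall that $X$ is $F$-split in the sense of Mehta--Ramanathan \cite{MR85} if $\calO_X\to F_*\calO_X$ splits. Ordinary abelian varieties, normal toric varieties and Schubert varieties are $F$-split, and on each of them a fixed power of every ample line bundle is very ample. The usual proofs exploit a group action. We show that the splitting alone suffices, with no normality or $\bbQ$-Gorenstein hypothesis.

\begin{theorem}\label{thm:split}
Let $X$ be an $F$-split projective scheme of dimension $n$ over an $F$-finite field, and let $L$ be an ample line bundle on $X$.
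\begin{enumerate}
\item $L^m$ is globally generated for $m\geq c_n$ and very ample for $m>(n+1)c_n$.
\item $\omega_X\otimes L^m$ is globally generated for $m>nc_n$. If $\omega_X$ is invertible, then $\omega_X\otimes L^m$ is very ample for $m>(n+1)c_n$.
\item The ring $\bigoplus_{m\geq 0}H^0(X,L^m)$ is generated in degrees at most $(n+1)c_n$.
\end{enumerate}
\end{theorem}

Part (2) says that Fujita's conjectures hold for $F$-split varieties up to the value of the constant. By \cite{GZZ22}, this becomes false if the splitting is dropped. For globally $F$-regular $\bbQ$-Fano varieties, effective bounds of a different kind, depending on the global $F$-signature, were recently given in \cite{Pre26}.

\subsection{Families and imperfect fields}
Both theorems are instances of the following statement. A Cartier operator on a coherent sheaf $N$ is an $\calO_X$-linear map $F^e_*N\to N$ for some $e\geq 1$.

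\begin{theorem}\label{thm:main}
Let $R$ be a noetherian $F$-finite ring, let $X$ be a projective $R$-scheme whose fibers have dimension at most $n$, and let $L$ be an ample line bundle on $X$. Suppose that for some $a\geq 0$ there is a Cartier operator on $L^a$ which is surjective at the point $x\in X$. Then $L^m$ is globally generated at $x$ for all $m\geq c_n(a+1)$.
\end{theorem}

The hypothesis concerns the total space only, so the geometric fibers may well be non-reduced. This matters already when $R$ is a field, since generic fibers of Mori fiber spaces between smooth varieties are regular but in general not smooth.

\begin{corollary}\label{cor:fano}
Let $X$ be a regular projective variety of dimension $n$ over an arbitrary field of characteristic $p$. If $-K_X$ is ample, then $-mK_X$ is very ample for all $m\geq (n+2)c_n$.
\end{corollary}

For surfaces, bounds of this kind are due to Tanaka \cite{Tan19}.

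\subsection{Seshadri constants}
As in \cite{Kol93}, we lower the dimension of the base locus one step at a time. Let $W$ be an irreducible component of the base locus of $L^m$ in a geometric fiber. By premultiplying an iterate of the given Cartier operator with as many sections vanishing on $W$ as it can bear, we obtain a nonzero Cartier operator on $L^b|_W$, where $b=a+nm+1$. The sections that this operator produces on $W$ come from $X$. This is in the spirit of Schwede's $F$-adjunction \cite{Sch09, Sch14} and of the $F$-threshold functions in \cite{Pre13, CTX15}, but we work only at the generic point of $W$.

It remains to produce a nonzero section. In characteristic $0$ this is done with the Hilbert polynomial and a vanishing theorem on $W$. Our $W$ has arbitrary singularities, and we use the following estimate instead.

\begin{theorem}\label{thm:seshadri-intro}
Let $W$ be a projective variety of dimension $d\geq 1$ over an algebraically closed field of characteristic $p$, and let $L$ be an ample line bundle. If $L^b$ carries a nonzero Cartier operator for some $b\geq 0$, then the Seshadri constant of $L$ at a general point is at least $1/\max\{b+1,(4d)^{2d}\}$.
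\end{theorem}

The proof is a self-improvement argument. A lower bound on the Seshadri constant at $y$ yields local coordinates of controlled degree. These allow us to take Frobenius roots of sections vanishing to high order at $y$, and the roots give a better lower bound. The idea of such a loop goes back to Demailly \cite{Dem93}, see also \cite{ELN96} for an algebraic treatment. Frobenius roots take over the roles played there by differentiation and by the vanishing theorem.

\section{Cartier operators and \texorpdfstring{$F$}{F}-purity}

Fix a prime $p$. Unless stated otherwise, all schemes are noetherian $\mathbb{F}_p$-schemes on which the absolute Frobenius $F$ is finite. A variety is an integral scheme, separated and of finite type over a field. We always write $q=p^e$, and for an ideal $I$ we denote by $I^{[q]}$ the ideal generated by the $q$-th powers of its elements.

\subsection{Cartier operators}
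Let $N$ be a coherent sheaf on a scheme $X$. A Cartier operator of level $q$ on $N$ is an $\calO_X$-linear map $\phi\colon F^e_*N\to N$ with $e\geq 1$, cf.~\cite{BB11}. Equivalently, it is an additive endomorphism of $N$ with $\phi(f^qs)=f\phi(s)$. Its $j$-th iterate is a Cartier operator of level $q^j$. The locus where $\phi$ is surjective is open, and all iterates are surjective there.

If $L$ is a line bundle and $\phi$ is a Cartier operator of level $q$ on $L^a$, the projection formula gives twists
\begin{equation}\label{eq:twist}
F^e_*L^{a+qi}\longrightarrow L^{a+i}, \qquad i\in\bbZ,
\end{equation}
which we still denote by $\phi$. They all coincide in a local trivialization of $L$.

\begin{definition}
A coherent sheaf $N$ on $X$ is $F$-pure at a point $x$ if it carries a Cartier operator which is surjective at $x$. It is $F$-pure if it is $F$-pure at every point.
\end{definition}

The operator may depend on $x$, but it has to be defined on all of $X$. If $X$ is $F$-split, then $\calO_X$ is $F$-pure. If some line bundle is $F$-pure at $x$, then $\calO_{X,x}\to F^e_*\calO_{X,x}$ splits for some $e\geq 1$, and in particular $\calO_{X,x}$ is reduced.

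\subsection{Pairs}\label{sec:pairs}
Let $X$ be projective over an $F$-finite field. Then $X$ has a dualizing complex $\omega_X^\bullet$ with $F^!\omega_X^\bullet\simeq\omega_X^\bullet$, and we denote its lowest cohomology sheaf by $\omega_X$.

A pair $(X,\Delta)$ consists of such an $X$ which is reduced, equidimensional, $S_2$ and Gorenstein in codimension $1$, together with an effective $\bbQ$-linear combination $\Delta$ of prime divisors at whose generic points $X$ is regular. Let $X^\circ\subset X$ be the open subset where $X$ is Gorenstein and the components of $\Delta$ are Cartier. Its complement has codimension at least $2$, and we define divisorial sheaves by pushing forward line bundles from $X^\circ$. We require that $r(K_X+\Delta)$ be Cartier for some $r\geq 1$, meaning that $r\Delta$ is integral and $\omega_X^{[r]}(r\Delta)$ is invertible.

The pair is sharply $F$-pure at $x$ if
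\begin{equation}\label{eq:sharp}
\calO_X\longrightarrow F^e_*\calO_X(\lceil (q-1)\Delta\rceil)
\end{equation}
splits at $x$ for some $e\geq 1$. Composing splittings shows that it then splits at $x$ for every multiple of $e$, see \cite[Proposition 3.3]{Sch08}. The following lemma is standard.

\begin{lemma}\label{lem:pairs}
Let $(X,\Delta)$ be a pair which is sharply $F$-pure at $x$, and let $N$ be a line bundle such that $N-(K_X+\Delta)$ is ample. Then $N$ is $F$-pure at $x$.
\end{lemma}

\begin{proof}
For $j\geq 0$, let $\calA_j$ be the divisorial sheaf which equals $N^j\otimes\omega_X^{-j}(-\lceil j\Delta\rceil)$ on $X^\circ$. Then $\calA_r$ is an ample line bundle and $\calA_{j+r}\simeq\calA_j\otimes\calA_r$, so $\calA_j$ is globally generated for $j\gg 0$. Choose $e$ such that \eqref{eq:sharp} splits at $x$ and $\calA_{q-1}$ is globally generated. Duality for $F^e$ gives an isomorphism of $F^e_*\calO_X$-modules
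\begin{equation}
\sHom_{\calO_X}\big(F^e_*(N(\lceil (q-1)\Delta\rceil)),N\big)\simeq F^e_*\calA_{q-1}
\end{equation}
over $X^\circ$, and hence over $X$, because both sides are pushforwards from $X^\circ$. After trivializing $N$ near $x$, a splitting of \eqref{eq:sharp} at $x$ can therefore be written as $\sum_i\phi_i(f_i\cdot-)$, with $\phi_i$ global sections of the left side and $f_i\in\calO_{X,x}$. Evaluating at $1$ shows that some $\phi_i(f_i)$ is a unit. The restriction of this $\phi_i$ to $F^e_*N$ is surjective at $x$.
\end{proof}

\subsection{Frobenius roots}\label{sec:roots}
Let $W$ be a variety of dimension $d\geq 1$ over an algebraically closed field $k$, and let $\theta$ be a nonzero Cartier operator of level $q$ on a line bundle $N$. Over the smooth locus, $\sHom_{\calO_W}(F^e_*N,N)$ is an invertible $F^e_*\calO_W$-module. We denote by $U_\theta\subset W$ the dense open set of smooth points at which $\theta$ generates it. Every iterate of $\theta$ is again a generator on $U_\theta$. This follows from the adjunction $\Hom_A(C,A)=\Hom_B(C,\Hom_A(B,A))$ for ring maps $A\to B\to C$, cf.~\cite[Lemma 3.9]{Sch09}.

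Fix a closed point $y\in U_\theta$ with local ring $(\calO,\frakm)$, a trivialization of $N$ at $y$, and regular parameters $x_1,\dots,x_d$. Every $f\in\calO$ has a unique expansion
\begin{equation}
f=\sum_{\alpha}f_\alpha^q\,x^\alpha, \qquad f_\alpha\in\calO,
\end{equation}
where $\alpha$ runs over $\{0,\dots,q-1\}^d$. The ideal $I_q(f)$ generated by the $f_\alpha$ is the Frobenius root of $f$ in the sense of \cite{BMS08}. By construction, $f\in I_q(f)^{[q]}$.

\begin{lemma}\label{lem:roots}
Let $f\in\calO$ and let $t\geq d$ be an integer.
\begin{enumerate}
\item The elements $\theta(x^\alpha f)$ generate $I_q(f)$. In particular, $\theta$ is surjective at $y$.
\item If $f\in\frakm^{tq}$, then $I_q(f)\subset\frakm^{t-d+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\theta(x^\beta f)=\sum_\alpha f_\alpha\theta(x^{\alpha+\beta})\in I_q(f)$. Conversely, since $\theta$ is a generator, the map $f\mapsto f_\alpha$ equals $\theta(g\cdot-)$ for some $g\in\calO$, and so $f_\alpha=\sum_\beta g_\beta\theta(x^\beta f)$. Taking $f=1$ gives surjectivity.

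For (2), note that the power series $f_\alpha^qx^\alpha\in k[\![x_1,\dots,x_d]\!]$ have no monomials in common, so each of them has order at least $tq$. Hence $q\ord(f_\alpha)\geq tq-d(q-1)>(t-d)q$.
\end{proof}

\section{Seshadri constants}\label{sec:seshadri}

In this section we prove Theorem \ref{thm:seshadri-intro}. We fix a projective variety $W$ of dimension $d\geq 1$ over an algebraically closed field $k$, an ample line bundle $L$, an integer $b\geq 0$, a nonzero Cartier operator $\theta$ on $L^b$, and a closed point $y\in U_\theta$. We keep the notation of \S\ref{sec:roots}, also write $\frakm$ for the ideal sheaf of $y$, and trivialize $L$ near $y$.

\subsection{Separation of jets}
The Seshadri constant of $L$ at $y$ is the positive real number
\begin{equation}
\ve:=\ve(L;y)=\inf_{C\ni y}\frac{L\cdot C}{\mult_yC},
\end{equation}
where $C$ runs over the integral curves through $y$. A set of sections of a line bundle $M$ separates $s$-jets at $y$ if it surjects onto $M\otimes\calO/\frakm^{s+1}$. Let $s(M;y)$ be the largest $s$ for which $H^0(W,M)$ does so. We need Demailly's formula
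\begin{equation}\label{eq:demailly}
\ve(L;y)=\lim_{m\to\infty}\frac{s(L^m;y)}{m},
\end{equation}
which holds at every smooth point of a projective variety, see \cite[Theorem 5.1.17]{Laz04}, and \cite{FM21} for arbitrary characteristic. The next lemma is the argument of Musta\c{t}\u{a}--Schwede \cite{MS14}.

\begin{lemma}\label{lem:jets}
Let $q$ be the level of $\theta$ and let $i,s\geq 0$. If $s(L^{b+qi};y)\geq (d+s)q$, then the subspace $\theta(H^0(W,L^{b+qi}))\subset H^0(W,L^{b+i})$ separates $s$-jets at $y$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:roots}, $\theta$ induces a surjection $\calO/\frakm^{(d+s)q}\to\calO/\frakm^{s+1}$. By assumption, $H^0(W,L^{b+qi})$ surjects onto its source.
\end{proof}

\subsection{Roots of global sections}
We introduce the integers
\begin{equation}\label{eq:constants}
h:=\Big\lfloor\frac{d+1}{\ve}\Big\rfloor+1,\qquad u:=b+d(b+h),\qquad t:=2(d+1)^2+d-1,
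\end{equation}
and the linear system
\begin{equation}
\Lambda:=H^0(W,L^{2u}\otimes\frakm^{t-d+1}).
\end{equation}
Let $\frakc\subset\calO_W$ be the base ideal of $\Lambda$, which is allowed to be zero. For the rest of the section, $q$ ranges over the levels of the iterates of $\theta$, and we write $\theta_q$ for the iterate of level $q$. It is important that $\Lambda$ does not depend on $q$.

\begin{lemma}\label{lem:global-roots}
For every $q$ and every $f\in H^0(W,L^{b+qu}\otimes\frakm^{tq})$, the germ of $f$ at $y$ lies in $\frakc_y^{\,q}$.
\end{lemma}

\begin{proof}
Since $h\ve>d+1$, formula \eqref{eq:demailly} shows that Lemma \ref{lem:jets} applies to a high iterate of $\theta$, with $i=h$ and $s=1$. Thus $H^0(W,L^{b+h})$ separates $1$-jets at $y$. Choose $s_0,\dots,s_d$ in this space such that $s_0(y)\neq 0$ and the $x_j=s_j/s_0$ are regular parameters at $y$.

For $\alpha\in\{0,\dots,q-1\}^d$, put $s^\alpha:=s_0^{dq-|\alpha|}s_1^{\alpha_1}\cdots s_d^{\alpha_d}$. This is a section of $L^{q(u-b)}$, so $s^\alpha f$ is a section of $L^{b+q(2u-b)}$, and \eqref{eq:twist} gives
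\begin{equation}
\theta_q(s^\alpha f)\in H^0(W,L^{2u}).
\end{equation}
The germ of this section at $y$ is $s_0^d\,\theta_q(x^\alpha f)$. By Lemma \ref{lem:roots}, these germs generate $I_q(f)$, which is contained in $\frakm^{t-d+1}$. Therefore the sections $\theta_q(s^\alpha f)$ belong to $\Lambda$, and $I_q(f)\subset\frakc_y$. We conclude that $f\in I_q(f)^{[q]}\subset\frakc_y^{\,q}$.
\end{proof}

Vanishing to order $tq$ at one point imposes few conditions, whereas vanishing to order $q$ along a positive-dimensional subvariety imposes many. The next lemma makes this precise.

\begin{lemma}\label{lem:count}
If the zero locus of $\frakc$ has a positive-dimensional irreducible component $Z$ through $y$, then $u\leq 2^{d-1}t^d$.
\end{lemma}

\begin{proof}
Give $Z$ its reduced structure, and put $z:=\dim Z\geq 1$ and $w:=d-z$. Let $(S,\frakn)$ be the local ring of $W$ at the generic point of $Z$. It is a localization of $\calO$ of dimension $w$, and $\frakc S$ is $\frakn$-primary. Let $\rho_q$ be the rank of the $k$-linear map $H^0(W,L^{b+qu})\to S/\frakc^qS$. By Lemma \ref{lem:global-roots},
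\begin{equation}\label{eq:upper}
\rho_q\leq\dim_k\calO/\frakm^{tq}=\frac{t^d}{d!}q^d+O(q^{d-1}).
\end{equation}
If $w=0$, then $\frakc=0$ and the map is injective, so asymptotic Riemann--Roch gives $u\leq t$. Assume from now on that $w\geq 1$.

The fiber cone $\bigoplus_{i\geq 0}\frakc^iS/\frakn\frakc^iS$ has dimension $w$, see \cite[Corollary 8.3.9]{HS06}, and it is generated as a $k(Z)$-algebra by the image of $\Lambda$ in degree $1$. Hence there are $\lambda_1,\dots,\lambda_w\in\Lambda$ whose images are algebraically independent over $k(Z)$. For each $j\geq 0$, choose a subspace $\Gamma_j\subset H^0(W,L^j)$ mapping isomorphically onto the image of the restriction map to $H^0(Z,L^j)$. The degree of $L$ on $Z$ is a positive integer, so Serre vanishing gives
\begin{equation}\label{eq:gamma}
\dim_k\Gamma_j\geq\frac{j^z}{z!}-O(1+j^{z-1}).
\end{equation}

We claim that the map
\begin{equation}
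\bigoplus_{\gamma\in\bbZ_{\geq 0}^w,\ |\gamma|\leq q/2}\Gamma_{b+u(q-2|\gamma|)}\longrightarrow H^0(W,L^{b+qu})\longrightarrow S/\frakc^qS,\qquad (g_\gamma)\longmapsto\sum_\gamma g_\gamma\lambda^\gamma,
\end{equation}
is injective. Suppose that $(g_\gamma)$ is a nonzero element of the kernel, and let $i$ be the least value of $|\gamma|$ with $g_\gamma\neq 0$. Since $i<q$, we get $\sum_{|\gamma|=i}g_\gamma\lambda^\gamma\in\frakc^{i+1}S\subset\frakn\frakc^iS$. By the choice of $\lambda_1,\dots,\lambda_w$, every $g_\gamma$ with $|\gamma|=i$ vanishes on $Z$. By the choice of the $\Gamma_j$ they are all zero, a contradiction.

Combining the claim with \eqref{eq:gamma} and comparing the resulting sum with an integral, we find
\begin{equation}
\liminf_{q\to\infty}\frac{\rho_q}{q^d}\geq\int_0^{1/2}\frac{\xi^{w-1}}{(w-1)!}\cdot\frac{u^z(1-2\xi)^z}{z!}\,d\xi=\frac{u^z}{2^w\,d!}.
\end{equation}
Together with \eqref{eq:upper}, this yields $u\leq u^z\leq 2^wt^d\leq 2^{d-1}t^d$.
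\end{proof}

\subsection{The lower bound}
We can now close the loop. The following is a precise form of Theorem \ref{thm:seshadri-intro}.

\begin{theorem}\label{thm:seshadri}
For every closed point $y\in U_\theta$, we have $\ve(L;y)^{-1}\leq\max\{b+1,(4d)^{2d}\}$.
\end{theorem}

\begin{proof}
Suppose first that the zero locus of $\frakc$ has a positive-dimensional component through $y$. Since $t\leq 8d^2$, Lemma \ref{lem:count} gives
\begin{equation}
\ve^{-1}<h\leq u\leq 2^{d-1}(8d^2)^d\leq (4d)^{2d}.
\end{equation}

Otherwise, for every integral curve $C$ through $y$ there is a section in $\Lambda$ which does not vanish identically on $C$. It vanishes at $y$ to order at least $t-d+1=2(d+1)^2$, so $2u\,(L\cdot C)\geq 2(d+1)^2\mult_yC$. Taking the infimum over $C$ and using $h\ve\leq d+1+\ve$, we obtain
\begin{equation}
(d+1)^2\leq u\ve=(d+1)b\ve+dh\ve\leq d(d+1)+(d+1)(b+1)\ve.
\end{equation}
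This says that $(b+1)\ve\geq 1$.
\end{proof}

\begin{remark}
If $W$ is normal, a nonzero Cartier operator of level $q$ on $L^b$ is the same as a nonzero section of $\calO_W((q-1)(bL-K_W))$. The hypothesis is thus an upper bound on the canonical class of $W$, and it places no restriction on the singularities of $W$ away from $y$.
\end{remark}

\section{Base loci}\label{sec:base}

In this section we prove Theorem \ref{thm:main}. Let $R$ be a noetherian $F$-finite local ring and let $k$ be an algebraic closure of its residue field. Let $X$ be a projective $R$-scheme whose geometric closed fiber $Y:=X\otimes_Rk$ has dimension at most $n$, and let $g\colon Y\to X$ be the projection. We fix an ample line bundle $L$ on $X$, an integer $a\geq 0$, and a Cartier operator $\phi$ on $L^a$. Now $q=p^e$ ranges over the levels of the iterates of $\phi$, and $\phi_q$ is the iterate of level $q$.

Let $V_m\subset H^0(Y,L^m)$ be the $k$-span of the image of $H^0(X,L^m)$, and let $B_m\subset Y$ be the set of its base points. This is the preimage of the base locus of $L^m$ on $X$. By Serre vanishing for the ideal of the closed fiber and flat base change, $V_m=H^0(Y,L^m)$ for $m\gg 0$.

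We call an integral closed subscheme $W\subset Y$ admissible if $\phi$ is surjective at the image of the generic point of $W$.

\subsection{Passing to the geometric fiber}
A Cartier operator on $X$ does not induce one on $Y$. However, we only need a map with values on $W$, and this can be obtained by premultiplying with constants. The reader interested in the case $R=k$ may take $\psi$ below to be $\phi_q$ followed by restriction to $W$.

\begin{lemma}\label{lem:fiber}
Let $W\subset Y$ be admissible. For every $q$ there is a nonzero $\calO_Y$-linear map $\psi\colon F^e_*(L^a|_Y)\to L^a|_W$ whose twists satisfy
\begin{equation}\label{eq:liftable}
\psi(V_{a+qi})\subset V_{a+i}|_W\qquad\text{for all } i\geq 0.
\end{equation}
\end{lemma}

\begin{proof}
Consider the finite $k$-algebra $T:=F^e_*R\otimes_Rk$ and the ring homomorphism
\begin{equation}
\pi\colon T\to F^e_*k,\qquad r\otimes\lambda\mapsto r\lambda^q.
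\end{equation}
It is surjective because $k$ is perfect. Every $\tau\in T$ satisfies $\tau^q=1\otimes\pi(\tau)$, so the kernel $\frakn$ of $\pi$ is nilpotent. The algebra $T$ acts on the $\calO_Y$-module $\calG:=g^*F^e_*L^a=F^e_*L^a\otimes_{F^e_*R}T$, and we have an isomorphism of $\calO_Y$-modules
\begin{equation}
\calG/\frakn\calG=F^e_*L^a\otimes_{F^e_*R}F^e_*k\simeq F^e_*(L^a|_Y),
\end{equation}
under which $s\otimes\lambda$ corresponds to $\lambda^qg^*s$, for $s$ a local section of $L^a$ and $\lambda\in k$.

Let $\Psi\colon\calG\to L^a|_W$ be the composite of $g^*\phi_q$ with the restriction to $W$. It is nonzero since $W$ is admissible. Let $j\geq 0$ be maximal with $\Psi(\frakn^j\calG)\neq 0$, and choose $\tau\in\frakn^j$ with $\Psi(\tau\cdot-)\neq 0$. This map kills $\frakn\calG$, so it induces a nonzero map $\psi\colon F^e_*(L^a|_Y)\to L^a|_W$. Write $\tau=\sum_l r_l\otimes\lambda_l$. For $s\in H^0(X,L^{a+qi})$ and $\lambda\in k$, we have
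\begin{equation}
\psi(\lambda^qg^*s)=\sum_l\lambda\lambda_l\,g^*\phi_q(r_ls)|_W\in V_{a+i}|_W.
\end{equation}
Every element of $V_{a+qi}$ is a sum of sections of the form $\lambda^qg^*s$, which proves \eqref{eq:liftable}.
\end{proof}

\subsection{Adjunction to a component of the base locus}
We next modify $\psi$ so that its source also lives on $W$. We have no control over the degrees of the equations of $W$. The point is that the number of these equations needed below is bounded independently of $q$.

\begin{proposition}\label{prop:adjunction}
Let $m\geq 1$, let $W$ be an admissible irreducible component of $B_m$, and put $b:=a+nm+1$. For every sufficiently large $q$, there is a nonzero Cartier operator $\vartheta_q$ of level $q$ on $L^b|_W$ such that
\begin{equation}\label{eq:lift}
\vartheta_q(H^0(W,L^{b+qi}))\subset V_{b+i}|_W\qquad\text{for all } i\geq 1.
\end{equation}
\end{proposition}

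\begin{proof}
Let $\frakb\subset\calO_Y$ be the base ideal of $V_m$, let $\calI\subset\calO_Y$ be the ideal of $W$, and choose $\ell\geq 1$ such that $\calI\otimes L^\ell$ is globally generated. Let $\eta$ be the generic point of $W$ and let $\frakp$ be the maximal ideal of $\calO_{Y,\eta}$. This local ring has dimension at most $n$ and infinite residue field, so $\frakp$ has a reduction $\frakq$ generated by at most $n$ elements, see \cite[Proposition 8.3.7]{HS06}. We have $\frakq^{nq}\subset\frakq^{[q]}$, and $\frakb_\eta$ is $\frakp$-primary because $W$ is a component of $B_m$. Hence there is an integer $\nu\geq 1$, independent of $q$, such that
\begin{equation}\label{eq:nu}
\frakp^{nq+\nu}\subset\frakp^{[q]}\qquad\text{and}\qquad\frakp^\nu\subset\frakb_\eta.
\end{equation}

Let $\psi$ be as in Lemma \ref{lem:fiber}. For a global section $\sigma$ of a power of $L|_Y$, write $\psi_\sigma:=\psi(\sigma\cdot-)$. The target of this map is a line bundle on the integral scheme $W$, so it is zero as soon as it is zero at $\eta$. In particular, $\psi_\sigma=0$ whenever the germ of $\sigma$ at $\eta$ lies in $\frakp^{[q]}$.

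Among all products of elements of $V_m$, including the empty one, let $\sigma_1$ be one with the largest number of factors such that $\psi_{\sigma_1}\neq 0$. By the first inclusion in \eqref{eq:nu}, it exists and has fewer than $nq+\nu$ factors. By maximality, $\psi_{\sigma_1}$ kills all local sections lying in $\frakb$. Similarly, among all products of elements of $H^0(Y,\calI\otimes L^\ell)$, let $\sigma_2$ be one with the largest number of factors such that $\psi_{\sigma_1\sigma_2}\neq 0$. By the second inclusion in \eqref{eq:nu}, it exists and has fewer than $\nu$ factors. By maximality, $\psi_{\sigma_1\sigma_2}$ kills all local sections lying in $\calI$.

The product $\sigma_1\sigma_2$ is a section of $L^j$ with $j\leq m(nq+\nu)+\ell\nu$, and so
\begin{equation}
j':=(q-1)(b-a)-j\geq q-nm-1-(m+\ell)\nu.
\end{equation}
For large $q$ we can therefore choose $\sigma_3\in H^0(Y,L^{j'})$ which does not vanish at $\eta$. Put $\sigma:=\sigma_1\sigma_2\sigma_3\in H^0(Y,L^{(q-1)(b-a)})$. The composite
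\begin{equation}
F^e_*(L^b|_Y)\xrightarrow{\ \sigma\ }F^e_*(L^{a+q(b-a)}|_Y)\xrightarrow{\ \psi\ }L^b|_W
\end{equation}
is nonzero and kills $F^e_*(\calI\otimes L^b)$. It thus induces a nonzero Cartier operator $\vartheta_q$ on $L^b|_W$.

Finally, take $q$ so large that in every degree $j''\geq q$ we have $V_{j''}=H^0(Y,L^{j''})$ and this space surjects onto $H^0(W,L^{j''})$. For $i\geq 1$, any $f\in H^0(W,L^{b+qi})$ then lifts to a section $\tilde f$ on $Y$, and $\sigma\tilde f\in V_{a+q(b-a+i)}$. By \eqref{eq:liftable}, $\vartheta_q(f)=\psi(\sigma\tilde f)$ lies in $V_{b+i}|_W$.
\end{proof}

\begin{remark}
The operators $\vartheta_q$ need not be iterates of one another, and the loci where they are surjective may vary with $q$. This will not matter, because we only evaluate sections at a general point of $W$, chosen after $q$.
\end{remark}

\subsection{Shrinking the base locus}
We use the operators $\vartheta_q$ twice: one of them bounds the Seshadri constant on $W$, and another one produces the section.

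\begin{proposition}\label{prop:step}
In the situation of Proposition \ref{prop:adjunction}, put $\beta:=\max\{b+1,(4n)^{2n}\}$. Then $W\not\subset B_{b+i}$ for every integer $i>n\beta$.
\end{proposition}

\begin{proof}
By \eqref{eq:lift}, it suffices to find a large $q$ such that $\vartheta_q(H^0(W,L^{b+qi}))\neq 0$. This is clear if $W$ is a point, so assume that $d:=\dim W\geq 1$. Applying Theorem \ref{thm:seshadri} to any one of the $\vartheta_q$, we get a smooth closed point $y_0\in W$ with $\ve(L|_W;y_0)\geq 1/\beta$. Then $i\,\ve(L|_W;y_0)>d$, so by \eqref{eq:demailly} we may fix a large $q$ such that $H^0(W,L^{b+qi})$ separates $dq$-jets at $y_0$. Separating $dq$-jets is an open condition on the smooth locus of $W$, since it means generating a bundle of principal parts. Hence it also holds at some closed point $y\in U_{\vartheta_q}$. Now Lemma \ref{lem:jets} with $s=0$ gives a section in $\vartheta_q(H^0(W,L^{b+qi}))$ which does not vanish at $y$.
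\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Global sections commute with localization on the base, so we may assume that $R$ is local and that $x$ lies in the closed fiber. Let $\phi$ be a Cartier operator on $L^a$ which is surjective at $x$, and choose a point $\bar x\in Y$ over $x$. The locus where $\phi$ is surjective is open, so every integral closed subscheme of $Y$ containing $\bar x$ is admissible.

Put $m_0:=a+(4n)^{2n}$, and let $m\geq m_0$ and $r\geq (n+1)^2$ be integers. For $b=a+nm+1$ we have $(4n)^{2n}\leq b+1\leq (n+1)m$. Thus $\beta=b+1$ in Proposition \ref{prop:step}, and
\begin{equation}
b+n\beta<(n+1)(b+1)\leq rm.
\end{equation}
By that proposition, no irreducible component of $B_m$ through $\bar x$ is contained in $B_{rm}$. Since $B_{rm}\subset B_m$, every component of $B_{rm}$ through $\bar x$ is then a proper closed subset of a component of $B_m$ through $\bar x$. As $\dim Y\leq n$, applying this $n+1$ times gives $\bar x\notin B_{r^{n+1}m}$.

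We use this for $r=(n+1)^2$ and for $r=(n+1)^2+1$. The corresponding values $N_1$ and $N_2$ of $r^{n+1}$ are coprime, and both are at most $N:=(4n)^{2n+2}$. The set of exponents $j$ such that $L^j$ is globally generated at $x$ is closed under addition, and it contains $N_1m$ and $N_2m$ for all $m\geq m_0$. Every integer which is at least $N_1N_2$ is a nonnegative integral combination of $N_1$ and $N_2$, so this set contains every integer which is at least $(N_1+N_2)m_0+N_1N_2$. We conclude because
\begin{equation}
(N_1+N_2)m_0+N_1N_2\leq 2N(a+N)+N^2\leq 3N^2(a+1)\leq c_n(a+1).\qedhere
\end{equation}
\end{proof}

\section{Very ampleness and applications}

\subsection{From freeness to very ampleness}
Once one free ample line bundle is available, Castelnuovo--Mumford regularity does the rest. The following lemma is essentially due to Keeler \cite{Kee08}, see \cite{Sch14} for pairs and \cite{Tan19} for imperfect fields. We include the proof in the generality that we need.

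\begin{lemma}\label{lem:keeler}
Let $X$ be projective over a noetherian $F$-finite ring $R$, with fibers of dimension at most $n$. Let $N$ be an $F$-pure coherent sheaf, and let $A$ and $H$ be ample line bundles with $H$ globally generated. Then $M:=N\otimes A\otimes H^n$ is globally generated. If $N$ is invertible, then $M\otimes H$ is very ample over $R$.
\end{lemma}

\begin{proof}
By quasi-compactness, there are finitely many Cartier operators on $N$ such that at each point one of them is surjective. Passing to iterates, we may assume that they have the same level $q$, as large as we wish. Thus $M$ is a quotient of a finite direct sum $\calG$ of copies of $(F^e_*N)\otimes A\otimes H^n$. For $1\leq i\leq n$, the group $H^i(X,\calG\otimes H^{-i})$ is a sum of copies of $H^i(X,N\otimes(A\otimes H^{n-i})^q)$, which vanishes for large $q$. For $i>n$ it vanishes by the bound on the fibers.

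Let $\pi\colon X\to\bbP^r_R$ be a finite morphism with $\pi^*\calO(1)\simeq H$. We have shown that $\pi_*\calG$ is $0$-regular, so it is globally generated, see \cite[Example 1.8.24]{Laz04}. The same then holds for its quotient $\pi_*M$, and hence for $M$.

Now suppose that $N$ is invertible. Let $Z$ be a closed subscheme of length at most $2$ in a geometric fiber $X\otimes_Rk$, and let $Z'\subset\bbP^r_k$ be its scheme-theoretic image, which also has length at most $2$. Since $\pi_*M$ is globally generated and $\pi$ is affine, the map
\begin{equation}
H^0(X,M)\otimes_RH^0(Z',\calO(1))\longrightarrow H^0(Z,M\otimes H)
\end{equation}
is surjective. Moreover, $H^0(\bbP^r_k,\calO(1))$ surjects onto $H^0(Z',\calO(1))$. Therefore the morphism defined by $H^0(X,M\otimes H)$ is a closed immersion on every geometric fiber. Being proper, it is a closed immersion.
\end{proof}

\begin{corollary}\label{cor:very-ample}
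Let $X$ be as in Lemma \ref{lem:keeler}, and let $L$ be an ample line bundle such that $L^a$ is $F$-pure for some $a\geq 0$. Then $L^m$ is very ample over $R$ for all $m>a+(n+1)c_n(a+1)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, $H:=L^{c_n(a+1)}$ is globally generated. Apply Lemma \ref{lem:keeler} with $N=L^a$ and $A$ a positive power of $L$.
\end{proof}

\subsection{Pairs and adjoint divisors}
We now deduce the statements about pairs from the introduction, writing divisors additively.

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
By Lemma \ref{lem:pairs}, $\calO_X(aL)$ is $F$-pure at every point where $(X,\Delta)$ is sharply $F$-pure. Part (1) follows from Theorem \ref{thm:main}, and part (2) from Corollary \ref{cor:very-ample}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:adjoint}]
Put $D:=r(K_X+\Delta)$, and let $\tau\geq 0$ be the least nonnegative real number such that $D+\tau A$ is nef. For every integer $t>\tau$, the Cartier divisor $L_t:=D+tA$ is ample, and so is
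\begin{equation}
L_t-(K_X+\Delta)=\Big(1-\frac1r\Big)L_t+\frac tr A.
\end{equation}
By Theorem \ref{thm:pairs} with $a=1$, the system $|2c_nL_t|$ is free and $2(n+2)c_nL_t$ is very ample. It thus suffices to prove that $\tau\leq r(2nc_n+2)$.

Take $t:=\lfloor\tau\rfloor+1$ and $s:=\lfloor(1-1/r)\tau\rfloor+1$. Then $D+sA-(K_X+\Delta)=(1-1/r)D+sA$ is ample, so $\calO_X(D+sA)$ is $F$-pure by Lemma \ref{lem:pairs}. Applying Lemma \ref{lem:keeler} with $H=2c_nL_t$, we see that
\begin{equation}
D+sA+A+2nc_nL_t=(1+2nc_n)D+(s+1+2nc_nt)A
\end{equation}
is free, and in particular nef. By the definition of $\tau$,
\begin{equation}
(1+2nc_n)\tau\leq s+1+2nc_nt\leq\Big(1-\frac1r\Big)\tau+2+2nc_n(\tau+1),
\end{equation}
which rearranges to $\tau/r\leq 2nc_n+2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
The variety $X$ is the base change of a projective variety $X_0$ over a finitely generated subfield, which is $F$-finite. By faithfully flat descent, $X_0$ is regular and $-K_{X_0}$ is ample. The sheaf $F_*\calO_{X_0}$ is locally free by Kunz's theorem, so $(X_0,0)$ is sharply $F$-pure. We apply Theorem \ref{thm:pairs} with $L=-K_{X_0}$ and $a=0$, and then extend scalars.
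\end{proof}

\subsection{Frobenius split schemes and boundedness}
It remains to treat the case of a global splitting.

\begin{proof}[Proof of Theorem \ref{thm:split}]
A splitting is a surjective Cartier operator on $\calO_X$, so (1) is the case $a=0$ of Theorem \ref{thm:main} and Corollary \ref{cor:very-ample}. Put $H:=L^{c_n}$. The trace $F_*\omega_X\to\omega_X$ is dual to the split injection $\calO_X\to F_*\calO_X$, so it is surjective. Thus (2) follows from Lemma \ref{lem:keeler} with $N=\omega_X$.

For (3), recall the argument of \cite{MR85}: the splitting embeds $H^i(X,L^m)$ into $H^i(X,L^{mq})$ for all $q$, so this group vanishes for $i,m>0$. Hence $L^m$ is $0$-regular with respect to $H$ whenever $m>nc_n$. By Mumford's theorem \cite[Theorem 1.8.5]{Laz04}, the multiplication map $H^0(X,L^m)\otimes H^0(X,H)\to H^0(X,L^{m+c_n})$ is surjective for these $m$. Therefore no generators are needed in degrees greater than $(n+1)c_n$.
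\end{proof}

Since our constants do not depend on $p$, they give boundedness over $\Spec\bbZ$.

\begin{corollary}\label{cor:bounded}
Fix integers $n,v\geq 1$ and $a\geq 0$. Consider all projective schemes $X$ of pure dimension $n$, over algebraically closed fields of any positive characteristic, which carry an ample line bundle $L$ of degree at most $v$ such that $L^a$ is $F$-pure. They all occur as geometric fibers of a single projective morphism between schemes of finite type over $\bbZ$.
\end{corollary}

\begin{proof}
Put $m:=(n+2)c_n(a+1)$ and $\delta:=m^nv$. Each $X$ is reduced, and by Corollary \ref{cor:very-ample} the complete linear system of $L^m$ embeds it with degree at most $\delta$. An irreducible component of degree $\delta'$ spans a linear space of dimension at most $\delta'+n-1$, and there are at most $\delta$ components, so $h^0(X,L^m)\leq (n+1)\delta$. It remains to invoke Chow's theorem that the reduced subschemes of given pure dimension and bounded degree in the geometric fibers of a projective space over $\bbZ$ form a bounded family, see \cite[\S 2]{Gro61}.
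\end{proof}

\begin{remark}
With $a=0$, the corollary bounds the $F$-split polarized varieties of given dimension and degree. With $L=2r(K_X+\Delta)$ and $a=1$, it bounds the underlying schemes of the sharply $F$-pure stable pairs of given dimension, volume and Cartier index $r$.
\end{remark}

\begin{thebibliography}{CTX15}

\bibitem[AS95]{AS95}
U.~Angehrn and Y.-T.~Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995).

\bibitem[BB11]{BB11}
M.~Blickle and G.~B\"ockle, \emph{Cartier modules: finiteness results}, J. Reine Angew. Math. \textbf{661} (2011).

\bibitem[BMS08]{BMS08}
M.~Blickle, M.~Musta\c{t}\u{a}, and K.~E.~Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. \textbf{57} (2008).

\bibitem[CTX15]{CTX15}
P.~Cascini, H.~Tanaka, and C.~Xu, \emph{On base point freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

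\bibitem[DCF15]{DCF15}
G.~Di Cerbo and A.~Fanelli, \emph{Effective Matsusaka's theorem for surfaces in characteristic $p$}, Algebra Number Theory \textbf{9} (2015).

\bibitem[Dem93]{Dem93}
J.-P.~Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. \textbf{37} (1993).

\bibitem[ELN96]{ELN96}
L.~Ein, R.~Lazarsfeld, and M.~Nakamaye, \emph{Zero-estimates, intersection theory, and a theorem of Demailly}, in: Higher-dimensional complex varieties (Trento, 1994), de Gruyter, 1996.

\bibitem[FM21]{FM21}
M.~Fulger and T.~Murayama, \emph{Seshadri constants for vector bundles}, J. Pure Appl. Algebra \textbf{225} (2021).

\bibitem[Fuj09]{Fuj09}
O.~Fujino, \emph{Effective base point free theorem for log canonical pairs---Koll\'ar type theorem}, Tohoku Math. J. \textbf{61} (2009).

\bibitem[Gro61]{Gro61}
A.~Grothendieck, \emph{Techniques de construction et th\'eor\`emes d'existence en g\'eom\'etrie alg\'ebrique IV: les sch\'emas de Hilbert}, S\'eminaire Bourbaki, exp.~221 (1961).

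\bibitem[GZZ22]{GZZ22}
Y.~Gu, L.~Zhang, and Y.~Zhang, \emph{Counterexamples to Fujita's conjecture on surfaces in positive characteristic}, Adv. Math. \textbf{400} (2022).

\bibitem[Han26]{Han26}
J.~Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem[HS06]{HS06}
C.~Huneke and I.~Swanson, \emph{Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Ser. 336, Cambridge Univ. Press, 2006.

\bibitem[Kee08]{Kee08}
D.~S.~Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. \textbf{130} (2008).

\bibitem[Kol93]{Kol93}
J.~Koll\'ar, \emph{Effective base point freeness}, Math. Ann. \textbf{296} (1993).

\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MR85]{MR85}
V.~B.~Mehta and A.~Ramanathan, \emph{Frobenius splitting and cohomology vanishing for Schubert varieties}, Ann. of Math. \textbf{122} (1985).

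\bibitem[MS14]{MS14}
M.~Musta\c{t}\u{a} and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014).

\bibitem[Mur24]{Mur24}
T.~Murayama, \emph{Effective Fujita-type theorems for surfaces in arbitrary characteristic}, preprint, 2024.

\bibitem[OAI26]{OAI26}
OpenAI, \emph{Fujita's freeness conjecture}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Pre13]{Pre13}
\emph{Effective freeness and very ampleness in positive characteristic}, preprint, arXiv:1303.2349.

\bibitem[Pre26]{Pre26}
\emph{Effective boundedness of Fano varieties from global $F$-signature}, preprint, arXiv:2612.27458.

\bibitem[R\"os26]{Ros26}
L.~R\"osler, \emph{On Seshadri constants of adjoint divisors on surfaces and threefolds in arbitrary characteristic}, arXiv:2601.16094.

\bibitem[SB91]{SB91}
N.~I.~Shepherd-Barron, \emph{Unstable vector bundles and linear systems on surfaces in characteristic $p$}, Invent. Math. \textbf{106} (1991).

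\bibitem[Sch08]{Sch08}
K.~Schwede, \emph{Generalized test ideals, sharp $F$-purity, and sharp test elements}, Math. Res. Lett. \textbf{15} (2008).

\bibitem[Sch09]{Sch09}
K.~Schwede, \emph{$F$-adjunction}, Algebra Number Theory \textbf{3} (2009).

\bibitem[Sch14]{Sch14}
K.~Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. \textbf{696} (2014).

\bibitem[Smi97]{Smi97}
K.~E.~Smith, \emph{Fujita's freeness conjecture in terms of local cohomology}, J. Algebraic Geom. \textbf{6} (1997).

\bibitem[Tan19]{Tan19}
H.~Tanaka, \emph{Boundedness of regular del Pezzo surfaces over imperfect fields}, arXiv:1905.00143.

\bibitem[Wit17]{Wit17}
J.~Witaszek, \emph{Effective bounds on singular surfaces in positive characteristic}, Michigan Math. J. \textbf{66} (2017).

\end{thebibliography}

\end{document}
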